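\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\E}{\mathbb E}
\newcommand{\knap}{\textsc{\#Knapsack}}
\DeclareMathOperator{\poly}{poly}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{\#Knapsack in Polylogarithmic Space and Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \knap\ problem we have $n$ items with integer weights at most $W$, and we want the number of subsets that fit in a capacity $C$. The known approximation schemes use time and space polynomial in $n$. We show that, apart from reading the input, polylogarithmic time and space suffice, and that no randomness is needed.

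Every instance can be replaced by one with only $\tO(1/\eps)$ distinct weights that has the same number of solutions, up to a factor $1+\eps$, at all capacities simultaneously. Here $\tO$ hides factors polylogarithmic in $nW/\eps$, and the bound is optimal up to such factors. This summary is computed in one pass with $\tO(1/\eps)$ bits of memory, and summaries can be merged any number of times without accumulating error. We also give an FPTAS for instances whose multiplicities are written in binary.

Together, these results give a streaming algorithm and a fully dynamic data structure that answer any capacity in $\poly(1/\eps,\log(nW))$ time. They also give an FPTAS for instances with exponentially many distinct weights, described as the path lengths of an acyclic graph.
\end{abstract}

\section{Introduction}\label{sec:intro}

An instance of \knap\ is a multiset $X$ of at most $n$ items, each with an integer weight between $0$ and $W$. For a capacity $C$, let $Z_X(C)$ be the number of subsets of $X$ of total weight at most $C$, where items of equal weight are distinguishable. Computing $Z_X(C)$ is \#P-hard, but it has a deterministic fully polynomial-time approximation scheme (FPTAS), and a long line of work has tried to lower the dependence of such schemes on $n$.

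We ask how much of this dependence is needed at all. Must an algorithm remember all the items? After one item changes, must it spend $n^{\Omega(1)}$ time to count again? A single item can change the count by a large factor, and $\ln Z_X(C)$, which may be of order $n$, has to be found up to an additive $\eps$. Even so, the answer to both questions is no.

\paragraph{Approximation schemes.}
Morris and Sinclair~\cite{MS} gave the first fully polynomial randomized scheme. For constant $\eps$, and ignoring logarithms, the randomized running time was reduced to $n^{2.5}$ by Dyer~\cite{Dyer}, to $n^{1.5}$ by Feng and Jin~\cite{FJ}, and to $n$ by Jin, Park and Saha~\cite{JPSrand}. Chen, Ma, Mao and Zhang~\cite{CMMZ} obtained $O(n+\eps^{-1-\gamma})$ for every fixed $\gamma>0$. The first deterministic schemes took cubic time~\cite{GKMSVV}; see also~\cite{Halman}. Gawrychowski, Markin and Weimann~\cite{GMW} reached $n^{2.5}$, and the best bound so far is $n^{2.4}$, due to Jin, Park and Saha~\cite{JPSdet}.

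\paragraph{Summaries and large multiplicities.}
The algorithms of~\cite{GMW,JPSdet} summarize a group of items by a \emph{sum approximation}, which amounts to a step function within a factor $1+\eps$ of $Z_X$. Such a function needs $\Omega(n)$ steps even when all weights are~$1$. Moreover, when two groups are combined their errors add, so a recursion pays for each of its nodes.

Having few distinct weights does not immediately help. Schemes for sums of independent random variables~\cite{LS} use a geometric grid of probabilities, and here the probabilities range down to $2^{-n}$. Exponential tilting, as used in~\cite{JPSrand,CMMZ}, turns the count into an expectation of size $\Omega(1/n)$, which is still too small to estimate by polylogarithmically many samples. A deterministic algorithm for a \emph{fixed} number of distinct weights appears in~\cite{CMMZ}. We know of no previous algorithm for \knap\ with polylogarithmic memory or polylogarithmic update and query time.

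\paragraph{Our results.}
Call two instances $X,Y$ \emph{$\eps$-equivalent} if $e^{-\eps}Z_X(C)\le Z_Y(C)\le e^{\eps}Z_X(C)$ for every real $C$. Since a count can have $n$ bits, to \emph{answer a query} $C\ge0$ means to output $\ln Z_X(C)$ with additive error at most $\eps$. The parameters $n$, $W$ and $\eps\in(0,1/4]$ are known in advance, and $\tO$ hides factors polylogarithmic in $nW/\eps$. All our algorithms are deterministic.

\begin{theorem}\label{thm:summary}
There is a one-pass algorithm that maintains an instance with $\tO(1/\eps)$ distinct dyadic rational weights that is $\eps$-equivalent to the items read so far. It uses $\tO(1/\eps)$ bits and $\tO(1)$ amortized time per item. Two such summaries can be merged in $\tO(1/\eps)$ time, and the same guarantees hold after any number of merges. If $n,W\ge1/\eps$, then $\Omega(1/\eps)$ distinct weights and $\Omega(1/\eps)$ bits are necessary.
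\end{theorem}

\begin{theorem}\label{thm:types}
For an instance given by $m$ distinct weights and their multiplicities in binary, a query can be answered in $\poly(m,1/\eps,\log(nW))$ time.
\end{theorem}

\begin{theorem}\label{thm:apps}
Every query can be answered in $\poly(1/\eps,\log(nW))$ time in each of the following settings.
\begin{enumerate}
\item The items arrive in a stream. The algorithm stores $\tO(1/\eps)$ bits and spends $\tO(1)$ amortized time per item.
\item Items are inserted and deleted. Each update takes $\tO(1/\eps)$ worst-case time.
\item The items are the $s$--$t$ paths of an acyclic graph with positive integer edge lengths, and the weight of a path is its length. Preprocessing takes $\tO(1/\eps)$ time per edge.
\end{enumerate}
\end{theorem}

In the last setting $n$ can be exponential in the size of the graph, and the total time is still polynomial in that size and in $1/\eps$. The first setting contains the ordinary problem, which it solves in $\tO(n)+\poly(1/\eps,\log(nW))$ time. Our bounds depend on $\log W$, unlike the arithmetic operation counts of~\cite{GMW,JPSdet}. The degree of the query time and the powers of the logarithms are large, and we have not optimized them.

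The main idea is to sparsify the instance instead of its counting function. Take a few nearby weights and move them, keeping their first power sums fixed, until two of them coincide. The two equal items can then be stored as one. The difficulty is that this step is performed $\Theta(n)$ times, and one step can already cause an error much larger than $\eps/n$. We perform the steps in \emph{batches}, and prove an error bound for any collection of similar batches that does not depend on how many there are. To answer a query, we show that after tilting, the counting function is either concentrated on a short interval or locally periodic. It therefore has a small table, which we compute with Euclid's algorithm.

Several ingredients come from earlier work. That power sums can be preserved with few distinct values is the degree principle of Timofte~\cite{Timofte}, and our step is an algorithmic form of Riener's proof by real-rooted polynomials~\cite{Riener}. Moment matching was applied to unweighted sums of Bernoulli variables, with additive error, by Daskalakis and Papadimitriou~\cite{DP}. Diakonikolas, Kane and Stewart~\cite{DKS} used it to reduce the number of distinct parameters of such sums. Our hierarchy of buffers follows quantile summaries~\cite{MP,ACHPWY}, and protecting the lighter half of a buffer is the standard way to get relative error there~\cite{CKLTV}. Exchange arguments for knapsack solutions appear in~\cite{Dyer,FJ,CMMZ}, and building a table by binary search goes back to $K$-approximation sets~\cite{HKMOS,Halman}.

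Section~\ref{sec:apx} introduces the operations on instances, and Section~\ref{sec:batch} bounds the error of a collection of batches. Section~\ref{sec:summary} builds the summary, and Section~\ref{sec:types} counts with few distinct weights. Section~\ref{sec:apps} combines the two algorithms.

\section{Approximation of an Instance}\label{sec:apx}

Throughout, $L=\lceil c\ln(2nW/\eps)\rceil$ for a sufficiently large absolute constant $c\ge100$. Thus $n,W,1/\eps\le e^{L/100}$, and we freely use inequalities that hold for all large $L$. An item of weight zero doubles every count, so we keep such items in a separate counter. From now on weights are positive, and in the analysis they may be real. We write $w(S)$ for the weight of a set $S$, and $X+V$ for the disjoint union of two instances.

\begin{definition}[equivalence]
We write $X\approx_\delta Y$ if $e^{-\delta}Z_X(C)\le Z_Y(C)\le e^\delta Z_X(C)$ for all real~$C$.
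\end{definition}

The following is the counterpart for instances of the rules for sum approximations in~\cite{GMW}.

\begin{lemma}[operations on instances]\label{lem:ops}
Suppose that $X\approx_\delta Y$.
\begin{description}
\item[Composition:] If $Y\approx_{\delta'}V$, then $X\approx_{\delta+\delta'}V$.
\item[Union:] For every instance $V$ we have $X+V\approx_\delta Y+V$.
\end{description}
\end{lemma}
\begin{proof}
The first claim is immediate. The second follows from $Z_{X+V}(C)=\sum_{S\subseteq V}Z_X(C-w(S))$.
\end{proof}

\paragraph{Tilting.}
For complex $s$ let $G_X(s)=\prod_{i\in X}(1+e^{-sw_i})=\sum_{S\subseteq X}e^{-sw(S)}$. For $\lambda\ge0$, the \emph{tilted distribution} $\Pr_\lambda$ gives the set $S$ probability $e^{-\lambda w(S)}/G_X(\lambda)$. It includes the items independently, with probabilities $p_i=1/(1+e^{\lambda w_i})\le1/2$. For every family $\mathcal F$ of subsets,
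\begin{equation}\label{eq:count}
|\{S\in\mathcal F: w(S)\le C\}|\le e^{\lambda C}G_X(\lambda)\Pr\nolimits_\lambda[\mathcal F].
\end{equation}
For a suitable $\lambda$, little is lost in this bound. This was shown in~\cite{JPSrand,CMMZ}, and we include the short proof from~\cite{CMMZ}.

\begin{lemma}\label{lem:tilt}
Let $|X|\le n$ and $C\ge0$. There is $\lambda\ge0$ such that $e^{\lambda C}G_X(\lambda)\le4nZ_X(C)$, and either $\lambda=0$ or $\Pr_\lambda[w(S)>C]=1/2$.
\end{lemma}
\begin{proof}
If $\Pr_0[w(S)\le C]\ge1/2$, take $\lambda=0$. Otherwise, by continuity, some $\lambda>0$ makes this probability exactly $1/2$. The Efron--Stein inequality for the indicator of $w(S)\le C$ gives
\[
\frac14\le\sum_i p_i(1-p_i)\Pr\nolimits_\lambda[C-w_i<w(S\setminus i)\le C]\le\sum_i\Pr\nolimits_\lambda[w(S\setminus i)\le C<w(S)].
\]
Each event on the right consists of at most $Z_X(C)$ sets, each of probability at most $e^{-\lambda C}/G_X(\lambda)$.
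\end{proof}

\paragraph{Pairing.}
Let $k=4L$ and $K=2k$. A \emph{window} is an instance $Y$ with exactly $K$ items, and its \emph{width} is $\max Y-\min Y$. Pairing turns half of the items of a window into equal pairs, while barely changing $G_Y$ at low frequencies.

\begin{lemma}[pairing]\label{lem:pair}
Let $Y$ be a window of width $\omega$ whose weights are multiples of $2^{-b}$ in $[1,W]$. In $\poly(L,b)$ time we can compute a window $Y'$ with the following properties.
\begin{enumerate}
\item Its weights are multiples of $2^{-b-k}$ in $[\min Y,\max Y]$.
\item It consists of $k/2$ pairs of equal weights and $k$ further items.
\item If $s=\lambda+it$ with $\lambda\ge0$ and $K\omega|s|\le1/2$, then $|G_Y(s)-G_{Y'}(s)|\le e^{-2L}\,\omega|s|\,G_Y(\lambda)$.
\end{enumerate}
Adding an integer to all weights of $Y$ adds the same integer to all weights of $Y'$.
\end{lemma}
\begin{proof}
If $\omega=0$ take $Y'=Y$. Otherwise $\omega\ge2^{-b}$. We compute with offsets from $a=\min Y$, which gives the last assertion. We create one pair in each of $k/2$ steps. In a step, take any $k$ unpaired items. If two of them have equal weights, pair them.

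Otherwise let their weights be $x_1<\dots<x_k$, and let $Q(x)=\prod_j(x-x_j)$. As $k$ is even, $Q$ is negative exactly on the intervals $(x_{2j-1},x_{2j})$, and it has one critical point in each. Let $c^*$ be the smallest of the values of $-Q$ at these critical points. Then $Q+c^*$ has two roots in each of these intervals, counted with multiplicity, and it has a double root. Replace $x_1,\dots,x_k$ by the roots of $Q+c^*$. Only the constant coefficient has changed. Hence the first $k-1$ elementary symmetric polynomials are preserved, and so is every symmetric polynomial of degree less than $k$.

We then round. Let $\gamma=2^{-b-k}\le2^{-k}\omega$, and approximate each root within $\gamma$ by a multiple of $\gamma$ in $[a,a+\omega]$. The critical points, $c^*$ and the roots can be approximated by bisection. An error $\beta$ in $c^*$ moves a root along its monotone branch by at most $4\beta^{1/k}$, because a monic polynomial of degree $k$ has absolute value at least $(\ell/4)^k$ somewhere on any interval of length $\ell$. So $\poly(L,b)$ bits suffice. Two of the approximations are within $2\gamma$ of each other. Move one onto the other and pair them. In total, rounding moves each root by at most $3\gamma$.

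It remains to prove the third property. Fix $s$, and put $\zeta=e^{-sa}$ and $\Lambda=(1+|\zeta|)^K$. For a window $V$ in $[a,a+\omega]$ define
\[
g_V(u)=\prod_{v\in V}\bigl(1+\zeta e^{-u(v-a)}\bigr),\qquad\text{so that } g_V(s)=G_V(s).
\]
We have $|g_V(u)|\le e\Lambda$ for $|u|\le1/(K\omega)$. The coefficient of $u^d$ in $g_V$ is a symmetric polynomial of degree at most $d$ in the weights. So the exact replacement changes $g_V$ by a function that vanishes to order $k$ at zero. By the Schwarz lemma, it changes $G_V(s)$ by at most
\[
2e\Lambda(K\omega|s|)^k\le4eK2^{-k}\omega|s|\Lambda .
\]
The derivative of $G_V(s)$ with respect to one weight has absolute value at most $|s|\Lambda$, so rounding adds at most $3k2^{-k}\omega|s|\Lambda$. Finally, $\Lambda\le e^{K\omega\lambda}G_Y(\lambda)\le2G_Y(\lambda)$. Over all steps the change is $O(L^22^{-4L})\,\omega|s|\,G_Y(\lambda)$, which is at most the stated bound.
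\end{proof}

\section{The Error of Many Batches}\label{sec:batch}

Fix an integer $J\ge L^4$.

\begin{definition}[batch]
A \emph{batch of type $(A,h)$} is a sequence of windows $Y_1,\dots,Y_{2J}$ with $\max Y_j\le\min Y_{j+1}$, such that all weights lie in $[A,(1+3/L)A]$ and all widths lie in $[h,2h]$. To \emph{compress} it is to replace $Y_j$ by the window $Y_j'$ of Lemma~\ref{lem:pair} for every $j>J$.
\end{definition}

The bound in the next lemma is the same for one batch and for $\Omega(n/(JK))$ of them.

\begin{lemma}\label{lem:main}
Let $D$ be a disjoint union of batches of the same type, with $|D|\le n$, and let $D'$ be the result of compressing all of them. Then $D\approx_\delta D'$ for $\delta=L^4/J$.
\end{lemma}
\begin{proof}
Let the type be $(A,h)$. We may assume that $h>0$, that $C\ge0$, and that $D$ is not empty, so $J\le n$. It suffices to show that $Z_{D'}(C)=(1\pm O(L^3/J))Z_D(C)$.

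\medskip\noindent\textbf{Small capacities.}
Suppose that $C\le L^2A$, so a solution has at most $x=L^2$ items. For each batch create $K$ new items of weight $\max Y_J$, and let $E$ be the set of all new items. In every batch, map the lower $J$ windows to themselves, $Y'_{J+1}$ to the new items, and $Y'_j$ to $Y_{j-1}$ for $j>J+1$. This injection from $D'$ to $D+E$ increases no weight, so $Z_{D'}(C)\le Z_{D+E}(C)$.

Split the $JK$ lower items of each batch evenly among its $K$ new items. Each $z\in E$ thus gets $J$ \emph{partners} of its own, none heavier than $z$. A solution of $D+E$ that contains some $z\in E$ yields at least $J-x$ solutions by exchanging $z$ for an unused partner. Any solution arises in at most $x$ such ways, since the added partner determines $z$. Hence
\[
(J-x)\bigl(Z_{D+E}(C)-Z_D(C)\bigr)\le xZ_{D+E}(C),
\]
and so $Z_{D'}(C)\le(1+2x/J)Z_D(C)$. The same argument applies with $D$ and $D'$ interchanged.

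\medskip\noindent\textbf{Large capacities.}
Now let $C>L^2A$. Take $\lambda$ from Lemma~\ref{lem:tilt} for $D$ and $C$, and put
\[
N=|D|,\qquad\mu=\sum_{i\in D}p_i,\qquad H=e^{\lambda C}G_D(\lambda)\le4nZ_D(C).
\]
If $\lambda=0$ then $\mu=N/2$. Otherwise $C/2\le\E\,w(S)\le2A\mu$. In both cases $\mu\ge L^2/4$. Since $\mu\le ne^{-\lambda A}$, we get $\lambda A\le L/100$. The weights differ by at most $3A/L$, so the $p_i$ are within a factor $2$ of each other, and $p_i\ge\mu/(2N)$. The windows of one batch give $2Jh\le3A/L$, so $\lambda h\le1/(50J)$. Set
\[
\sigma=L^2h,\qquad\Delta=L^3h,\qquad\text{so that }\lambda\sigma\le\lambda\Delta\le1/50 .
\]
We show that few sets have weight close to $C$, and that the counts agree once the threshold is smoothed at scale $\sigma$.

\medskip\noindent\emph{Step 1: few sets lie near the threshold.}
An interval of length $4\Delta$ meets at most $4L^3+2$ windows of each batch. It therefore contains at most $\eta N$ items of $D$, where $\eta=3L^3/J<1/2$. Let $D^-$ and $D^+$ be the lightest and the heaviest quarter of $D$. Then every item of $D^+$ is heavier than every item of $D^-$ by more than $4\Delta$.

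Call $S\subseteq D$ \emph{typical} if $|S|\le2\mu$, $|S\cap D^+|\ge\mu/16$ and $|D^-\setminus S|\ge N/16$. Under $\Pr_\lambda$ these three quantities have means $\mu$, at least $\mu/8$, and at least $N/8$. By Chernoff bounds, $S$ is atypical with probability at most $3e^{-\mu/64}\le e^{-L}$. By~\eqref{eq:count}, at most $2e^{-L}H$ atypical sets have weight at most $C+2\Delta$.

Let $S$ be typical with $w(S)\in(C-2\Delta,C+2\Delta]$. Exchanging an item of $S\cap D^+$ for an item of $D^-\setminus S$ gives a set $S'$ with $w(S')\le C-2\Delta$ and $|S'|\le2\mu$. There are at least $\mu N/256$ such exchanges. Given $S'$, there are at most $2\mu$ choices for the added item. The weight of the removed item is then confined to an interval of length $4\Delta$, which leaves at most $\eta N$ choices. Double counting gives
\begin{equation}\label{eq:boundary}
Z_D(C+2\Delta)-Z_D(C-2\Delta)\le512\,\eta\,Z_D(C)+2e^{-L}H.
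\end{equation}

\noindent\emph{Step 2: the smoothed counts agree.}
Let $\Phi$ be the standard normal distribution function, and let $\widetilde Z_X(y)=\sum_{S\subseteq X}\Phi((y-w(S))/\sigma)$. The two-sided Laplace transform of $\Phi(\cdot/\sigma)$ is $e^{\sigma^2s^2/2}/s$. Inverting it along $s=\lambda+it$ gives
\begin{equation}\label{eq:inversion}
\widetilde Z_D(y)-\widetilde Z_{D'}(y)=\frac1{2\pi}\int_{-\infty}^{\infty}\frac{G_D(s)-G_{D'}(s)}{s}\,e^{sy+\sigma^2s^2/2}\,dt.
\end{equation}
This also holds for $\lambda=0$, because $G_D(0)=G_{D'}(0)$ makes the integrand entire.

Let $t_0=1/(64Lh)\ge\lambda$. For $|t|\le t_0$, Lemma~\ref{lem:pair} applies to every window. Taking $t=0$ shows that pairing any collection of the windows multiplies $G_D(\lambda)$ by at most $(1+e^{-2L})^n\le2$. In particular $G_{D'}(\lambda)\le2G_D(\lambda)$. Replacing the windows one at a time, and using $|G_V(s)|\le G_V(\lambda)$ for the other factors, we obtain
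\[
|G_D(s)-G_{D'}(s)|\le4nh\,e^{-2L}|s|\,G_D(\lambda)\qquad\text{for }|t|\le t_0.
\]
For $|t|>t_0$ we use the bound $3G_D(\lambda)$. If $|y-C|\le\Delta$, then $|e^{sy+\sigma^2s^2/2}|\le2e^{\lambda C}e^{-\sigma^2t^2/2}$. Since $\sigma t_0=L/64$, equation~\eqref{eq:inversion} yields, for such $y$,
\begin{equation}\label{eq:smooth}
|\widetilde Z_D(y)-\widetilde Z_{D'}(y)|\le O\bigl(ne^{-2L}+e^{-(L/64)^2/2}\bigr)H\le e^{-L}H.
\end{equation}

\noindent\emph{Step 3: removing the smoothing.}
For $X\in\{D,D'\}$ and $|y-C|\le\Delta$ we claim that
\begin{equation}\label{eq:sandwich}
Z_X(y-\Delta)-e^{-L}H\le\widetilde Z_X(y)\le Z_X(y+\Delta)+e^{-L}H.
\end{equation}
There are at most $2H$ sets of weight at most $y-\Delta$, and each contributes at least $1-e^{-L^2/2}$ to $\widetilde Z_X(y)$. This gives the left inequality. A set of weight $y+\Delta+u$ with $u>0$ contributes at most $e^{-(\Delta+u)^2/(2\sigma^2)}\le e^{-L^2/2}e^{-\lambda u}$. These contributions sum to at most $e^{-L^2/2}e^{\lambda(y+\Delta)}G_X(\lambda)\le4e^{-L^2/2}H$, which gives the right inequality.

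Applying~\eqref{eq:smooth} and~\eqref{eq:sandwich} at $y=C\pm\Delta$, we get
\[
Z_D(C-2\Delta)-3e^{-L}H\le Z_{D'}(C)\le Z_D(C+2\Delta)+3e^{-L}H.
\]
Together with~\eqref{eq:boundary} this gives $|Z_{D'}(C)-Z_D(C)|\le(512\eta+20ne^{-L})Z_D(C)$. As $ne^{-L}\le1/n\le1/J$, the relative error is $O(L^3/J)$.
\end{proof}

\section{The Algorithm for Summarizing an Instance}\label{sec:summary}

In this section we prove Theorem~\ref{thm:summary}. Set
\[
J=\lceil5L^{11}/\eps\rceil,\qquad B=5L^3,\qquad M=2JKB.
\]
Cover $[1,W]$ by at most $L^2$ \emph{classes} $[A,(1+1/L)A)$, where $A$ ranges over the powers of $1+1/L$. The \emph{scale} of a window is its width rounded down to a power of two, or $0$ if its width is $0$.

\paragraph{The algorithm.}
There is a buffer for every class, \emph{level} $a\ge0$ and \emph{round} $r\ge0$. An \emph{entry} of a buffer at level $a$ is a weight, and it stands for $2^a$ items of that weight. A new item enters level $0$, round $0$ of its class. To merge two summaries, we unite their corresponding buffers. After either operation, as long as some buffer has at least $M$ entries, we \emph{compact} it as follows.
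\begin{enumerate}
\item Sort $M$ of its entries and cut them into $2JB$ consecutive windows.
\item Remove $2J$ of these windows that have the same scale. They form a batch. Compress it.
\item Turn each of the pairs created into one entry at level $a+1$, round $0$. Move all other entries of the compressed batch, including its lower half, to level $a$, round $r+1$.
\end{enumerate}
The weights stay in their class, and the number of items represented does not change.

\paragraph{Correctness.}
Consider all compactions in the history of a summary, including those in the summaries merged into it. Items only move forward in the lexicographic order of $(a,r)$, and a compaction sends exactly three quarters of its entries to the next round. So the entries that ever reach $(a,r)$ stand for at most $(3/4)^rn$ items. It follows that $a,r<L$.

Call $\ell=aL+r<L^2$ the \emph{stage} of a buffer. Every compaction moves its entries to later stages. By induction, using Lemma~\ref{lem:pair} with $b=k\ell$, the entries at stage $\ell$ are multiples of $2^{-k\ell}$. Hence nonzero widths lie in $[2^{-4L^3},W]$, and there are at most $B$ scales. So step~2 is always possible.

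For the analysis, reorder the compactions by stage. Let $X_\ell$ be the instance obtained from the input by performing all compactions of stages less than $\ell$. Then $X_0$ is the input and $X_{L^2}$ is the instance represented by the summary. The compactions of stage $\ell$ consume disjoint sets of entries. Each of these entries is an input item or was created by a compaction of an earlier stage, so all of them are present in $X_\ell$.

A compaction at level $a$ compresses $2^a$ identical batches of items. Thus $X_{\ell+1}$ is obtained from $X_\ell$ by compressing disjoint batches, and these have at most $L^2B$ different types. Apply Lemma~\ref{lem:main} once for each stage and type. By Lemma~\ref{lem:ops}, the total error is at most
\[
L^2\cdot L^2B\cdot\frac{L^4}{J}=\frac{5L^{11}}{J}\le\eps .
\]

\paragraph{Time complexity.}
A compaction takes $\tO(J)$ time. Give an entry at stage $\ell$ the potential $L^2-\ell$. An insertion adds $L^2$ to the total potential, and a compaction lowers it by at least $2JK$. So the amortized time per item is $\tO(1)$. Two summaries have total potential $\tO(J)$, so a merge causes $\tO(1)$ compactions and takes $\tO(1/\eps)$ time in the worst case.

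\paragraph{Space complexity.}
There are at most $L^4$ buffers. Between operations each has fewer than $M$ entries, of $O(L^3)$ bits each, and compactions never increase the number of entries. The total is $\tO(1/\eps)$ bits.

\paragraph{A matching lower bound.}
Let $q=\lfloor1/(4\eps)\rfloor$, and let $X$ be any set of $q$ distinct integers in $[2q,4q)$. For $0\le C<4q$, the count $Z_X(C)$ is one plus the number of weights that are at most $C$. Distinct integers in $[1,q+1]$ differ by a factor of at least $1+4\eps>e^{2\eps}$, so the approximate counts determine $X$. A summary therefore needs $\log_2\binom{2q}{q}\ge q$ bits. Moreover, an instance $Y\approx_\eps X$ has no weight below $2q$, so below $4q$ the function $Z_Y$ jumps only at $0$ and at weights of $Y$. It must jump at every element of $X$, so $Y$ has at least $q$ distinct weights. This completes the proof of Theorem~\ref{thm:summary}.

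\section{The Algorithm for Counting with Few Distinct Weights}\label{sec:types}

In this section we prove Theorem~\ref{thm:types}. The instance $X$ has $n_j$ items of integer weight $w_j\ge1$, for $j=1,\dots,m$. We may assume that $C$ is an integer with $0\le C\le nW$. Below, ``polynomial'' means polynomial in $m$, $1/\eps$ and $L$. Put
\[
\delta=\frac{\eps}{16m},\qquad\tau=\frac{\eps}{300n},\qquad\text{so that }\delta\tau\ge e^{-L/10}.
\]

\subsection{The tilted counting function}

The function $\Psi(\lambda)=\lambda C+\ln G_X(\lambda)$ is convex, and $|\Psi'|\le nW$. For $\lambda\ge\lambda_1=1+\ln n$ we have $\Psi(\lambda)\ge\lambda_1C\ge\Psi(\lambda_1)-1$. So bisection finds a rational $\lambda\in[1/(nW),\lambda_1]$ at which $\Psi$ is within $2$ of its infimum over $[0,\infty)$. Fix this $\lambda$.

Let $N_j$ be independent binomial variables with parameters $n_j$ and $p_j=1/(1+e^{\lambda w_j})$. Write $q_j$ for the probability mass function of $N_j$ and $\sigma_j$ for its standard deviation. Let $g(y)=e^{-\lambda y}$ for $y\ge0$, and $g(y)=0$ for $y<0$. By the definition of tilting and by Lemma~\ref{lem:tilt},
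\begin{equation}\label{eq:rho}
Z_X(C)=e^{\Psi(\lambda)}\rho,\qquad\text{where }\rho=\E\,g\Bigl(C-\sum_jw_jN_j\Bigr)\ge\frac1{30n}.
\end{equation}
With probability at least $1-ne^{-L}$ we have $N_j=0$ for all $j$ with $\lambda w_j>L$. Discard these variables, which changes the expectation by at most $ne^{-L}\le\tau$. Let $m$ now count the remaining ones. If there are none, the expectation is $g(C)$ and we are done. Otherwise order them so that $w_j\sigma_j\le2w_1\sigma_1$ for all $j$. For integers $y$ and $0\le j\le m$ define
\[
f_j(y)=\tau+\E\,g\Bigl(y-\sum_{i\le j}w_iN_i\Bigr).
\]
Then $\tau\le f_j\le2$, and
\begin{equation}\label{eq:rec}
f_j(y)=\sum_xq_j(x)f_{j-1}(y-w_jx),\qquad\rho\le f_m(C)\le\rho+2\tau\le e^{\eps/5}\rho .
\end{equation}

\begin{lemma}\label{lem:shape}
We can compute integers $u_1,\dots,u_m$ and positive integers $\Gamma,P,R$ such that $\lambda P$ and $\Gamma/(PR)$ are polynomially bounded, and the following hold for $1\le j\le m$.
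\begin{description}
\item[Monotonicity:] $f_j(y')\ge e^{-\lambda(y'-y)}f_j(y)$ whenever $y'\ge y$.
\item[Concentration:] $f_j(y)\le e^\delta\tau$ whenever $|y-u_j|>\Gamma$.
\item[Periodicity:] $f_j(y+rP)\le e^\delta f_j(y)$ for all integers $y$ and $r$ with $|r|<R$.
\end{description}
\end{lemma}
\begin{proof}
Monotonicity holds for $g$ and for constants, and averaging preserves it.

Let $u_j$ be an integer within $1$ of $\E\sum_{i\le j}w_iN_i$, and let $\Gamma=\lceil2mLw_1\sigma_1+2mL^2/\lambda\rceil+1$. By Bernstein's inequality, $|N_i-\E N_i|\le L(\sigma_i+1)$ except with probability $2e^{-L}$. Suppose that this holds for all $i$ and that $|y-u_j|>\Gamma$. Since $w_i\le L/\lambda$, the argument of $g$ is then either negative or larger than $L/\lambda$. Hence $f_j(y)\le\tau+(2m+1)e^{-L}\le e^\delta\tau$.

If $\lambda w_1\sigma_1\le100L^2/\delta$, take $P=2\Gamma+1$ and $R=1$. Then $\lambda P=O(mL^3/\delta)$, and periodicity is trivial.

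Otherwise $\sigma_1\ge100L/\delta$ and $1/\lambda\le w_1\sigma_1$. Take $P=w_1$ and $R=\lfloor\delta\sigma_1/(20L)\rfloor$, so that $\lambda P\le L$ and $\Gamma/(PR)=O(mL^3/\delta)$. Both $n_1p_1$ and $n_1(1-p_1)$ are at least $\sigma_1^2$. So for $|z-n_1p_1|\le3L\sigma_1$, the logarithm of
\[
\frac{q_1(z+1)}{q_1(z)}=\frac{n_1-z}{n_1(1-p_1)}\cdot\frac{n_1p_1}{z+1}
\]
is at most $10L/\sigma_1$ in absolute value. Now write $f_1(y+rP)=\tau+\sum_xq_1(x+r)g(y-w_1x)$. The terms with $|x+r-n_1p_1|>2L\sigma_1$ sum to at most $2e^{-L}\le\delta\tau$. In every other term $q_1(x+r)\le e^\delta q_1(x)$. This proves periodicity for $f_1$, and it passes to every $f_j$ by~\eqref{eq:rec}.
\end{proof}

\subsection{Periodic tables}

A \emph{rectangle} is a set of integers $\{y_0+rP+x:0\le r<R,\ \alpha\le x<\beta\}$, where $0\le\alpha<\beta\le P$. A \emph{table} is a function on the integers that is constant on each of polynomially many disjoint rectangles or intervals, and constant outside their union. We say that a function $F$ is a \emph{$\kappa$-approximation} of $f$ if $f\le F\le e^\kappa f$. We always have $\kappa\le1$. We need two operations.

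\begin{lemma}[sparsification]\label{lem:sparsify}
Let $j\ge1$ and let $\phi$ be a $\kappa$-approximation of $f_j$. With polynomially many evaluations of $\phi$ we can construct a table that is a $(\kappa+5\delta)$-approximation of $f_j$. The bound on its size does not depend on $\phi$.
\end{lemma}
\begin{proof}
Cover $[u_j-\Gamma,u_j+\Gamma]$ by polynomially many disjoint blocks of $PR$ consecutive integers. Outside the blocks use the value $e^\delta\tau$. Cut the first $P$ integers of each block into at most $1+\lambda P/\delta$ cells of diameter at most $\delta/\lambda$.

Let $y$ be the left end of a cell. If the value of $\phi$ at the right end is at most $e^\delta\phi(y)$, let $y'$ be the right end. Otherwise binary search finds $y'\ge y$ in the cell with $\phi(y')\le e^\delta\phi(y)<\phi(y'+1)$. This search does not require $\phi$ to be monotone. By the monotonicity property of $f_j$,
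\[
e^{-\kappa-\delta}\phi(y)\le f_j(z)\le e^{2\delta}\phi(y)\qquad\text{for }y\le z\le y'.
\]
By periodicity, $f_j$ lies between $e^{-\kappa-2\delta}\phi(y)$ and $e^{3\delta}\phi(y)$ on the whole rectangle $\{z+rP:y\le z\le y',\ 0\le r<R\}$. Assign the value $e^{3\delta}\phi(y)$ to this rectangle, and continue from $y'+1$ until the cell is exhausted. The values $\phi(y)$ lie in $[\tau,2e]$ and grow by a factor of at least $e^\delta$ each time, so a cell produces $O(L/\delta)$ rectangles.
\end{proof}

\begin{lemma}[convolution]\label{lem:convolve}
Given a table $F$ that is a $\kappa$-approximation of $f_{j-1}$, we can evaluate a $(\kappa+2\delta)$-approximation of $f_j$ at any point in polynomial time.
\end{lemma}
\begin{proof}
The function $q_j$ is unimodal, with its mode within $1$ of $n_jp_j$, and Stirling's series evaluates $\ln q_j(x)$ to $O(L)$ bits in $\poly(L)$ time. Binary search on each side of the mode gives a step function $\tilde q$ on $\{0,\dots,n_j\}$ with $O(L/\delta)$ steps and $q_j\le\tilde q\le e^\delta q_j+e^{-L}$. Let $\phi(y)=\sum_x\tilde q(x)F(y-w_jx)$. By~\eqref{eq:rec},
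\[
f_j\le\phi\le e^{\kappa}\bigl(e^\delta f_j+2(n+1)e^{-L}\bigr)\le e^{\kappa+2\delta}f_j.
\]
To evaluate $\phi(y)$, it suffices to count, for each step of $\tilde q$ and each piece of $F$, the integers $x$ in the step for which $y-w_jx$ lies in the piece. This is immediate for an interval. For a rectangle put $v=y-w_jx-y_0$. The condition $0\le v<PR$ restricts $x$ to an interval, and the indicator of $\alpha\le(v\bmod P)<\beta$ equals
\[
\Bigl\lfloor\frac{v-\alpha}{P}\Bigr\rfloor-\Bigl\lfloor\frac{v-\beta}{P}\Bigr\rfloor .
\]
So we need two sums of the form $\sum_{0\le x<T}\lfloor(ax+b)/P\rfloor$. These are computed exactly in $\poly(L)$ time by the standard Euclidean recursion: reduce $a$ and $b$ modulo $P$, and then count the lattice points under the line by rows instead of columns, which exchanges the roles of $a$ and $P$. The count for the constant outside the pieces follows by subtraction.
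\end{proof}

\paragraph{The algorithm.}
Start with a table $F_0$ that is a $\delta$-approximation of $f_0=\tau+g$. It uses $O(L/\delta)$ intervals of diameter at most $\delta/\lambda$ that cover $[0,L/\lambda]$, and the value $e^\delta\tau$ elsewhere. For $j=1,\dots,m$, obtain $F_j$ from $F_{j-1}$ by Lemma~\ref{lem:convolve} followed by Lemma~\ref{lem:sparsify}. Output $\Psi(\lambda)+\ln F_m(C)$.

\paragraph{Correctness.}
The table $F_m$ is a $\kappa$-approximation of $f_m$ with $\kappa=(7m+1)\delta\le\eps/2$. By~\eqref{eq:rho} and~\eqref{eq:rec}, the output is within $0.7\eps$ of $\ln Z_X(C)$. The rest of the error budget covers finite precision. Positions and lattice point counts are exact integers of $O(L)$ bits, and the choice of the parameters in Lemma~\ref{lem:shape} has constant-factor slack. Table values are positive and are only added, multiplied and compared, so $O(L)$ significant bits suffice for them.

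\paragraph{Time complexity.}
There are $m$ iterations. Each makes polynomially many evaluations on a table whose size is bounded by one fixed polynomial. This proves Theorem~\ref{thm:types}.

\section{Streams, Updates and Implicit Instances}\label{sec:apps}

We now prove Theorem~\ref{thm:apps}. In each setting we maintain a summary with error $\eps/2$. To answer a query, multiply its weights and the capacity by $2^{4L^3}$, which makes the weights integers of $O(L^3)$ bits. Then apply Theorem~\ref{thm:types} with error $\eps/2$ and $m=\tO(1/\eps)$. For a stream, Theorem~\ref{thm:summary} supplies the summary directly.

\paragraph{Insertions and deletions.}
Place the items in the leaves of a complete binary tree of depth $\lceil\log_2n\rceil$, of which we store only the nonempty nodes, and keep a dictionary from weights to leaves. Each internal node stores the merge of the summaries of its children. An update recomputes the summaries on one path to the root, in $\tO(1/\eps)$ worst-case time. The summary at the root is obtained from the current items by merges alone, so its error is at most $\eps/2$ however many updates have occurred.

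A summary has no more entries than items, so the structure uses $\tO(1)$ bits per item. Storing the items is unavoidable here: queries reveal the lightest weight exactly, and by repeatedly deleting it one recovers the whole instance.

\paragraph{Paths in an acyclic graph.}
We add one more operation on summaries. To \emph{shift} by an integer $d\ge0$, add $d$ to every entry, move the entry to its new class at the same level and round, and compact as needed. Like a merge, this takes $\tO(1/\eps)$ time.

Delete the vertices that lie on no $s$--$t$ path, and process the others in topological order. The summary of the $s$--$v$ paths is obtained by merging, over all edges $(u,v)$, a copy of the summary at $u$ shifted by the length of the edge. An edge leaving $s$ contributes a single item.

For the analysis, unfold this computation into a tree, whose leaves correspond to the $s$--$t$ paths. Add to the weights in every compaction the sum of all shifts performed after it. Since pairing commutes with integer shifts, the result is the compression of the shifted windows, and their widths are unchanged. Shifting does not increase the ratio of the largest weight of a batch to the smallest. So if the smallest weight now lies in the class that starts at $A$, then all weights lie in $[A,(1+1/L)^2A]\subseteq[A,(1+3/L)A]$. The shifted windows thus form a batch of one of the same $L^2B$ types, and the correctness proof of Section~\ref{sec:summary} applies unchanged.

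\end{document}
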